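\documentclass[a4paper,10pt]{article}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem*{thmh}{Theorem (Harris et al. \cite{HHK})}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Prob}{\mathbb{P}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\dd}{\,\mathrm{d}}
\title{Relaxation time and quasi-stationary regime of a BBM with absorption}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\begin{abstract}
We consider a branching Brownian motion with drift $-c$, killed at $0$ and normalised so that it can survive if and only if $c<2$. Derrida and Simon \cite{DS,SD} predicted that, as $c\uparrow2$, the extinction probability relaxes in a time $\frac{\pi}{2}(2-c)^{-3/2}$, and that the process conditioned to have a single survivor at a remote time reaches a universal quasi-stationary regime. We prove these predictions for every reproduction law with finite variance. The regime exists exactly when $c$ lies in an interval $(c_1,2)$, where $c_1$ may be positive. As $c\uparrow2$, its mean size is equivalent to an identified constant times $e^L/L^3$, where $L=\pi/\sqrt{1-c^2/4}$. We also determine the fluctuations: the size divided by its mean converges to an explicit stationary Markov process with exponential marginals.
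\end{abstract}

\section{Introduction and main results}

We consider a branching Brownian motion on $(0,\infty)$ with an absorbing wall at $0$. Under $\Prob_x$ there is initially one particle, at $x>0$. Particles move independently with generator $\partial_x^2-c\,\partial_x$, where $c>0$, and are removed when they hit $0$. At rate $\beta$, each of them is replaced by a random number $\xi$ of children. We write $G$ for the generating function of $\xi$, $R_G$ for its radius of convergence and $q$ for its smallest fixed point in $[0,1]$. Our standing assumptions are
\begin{equation}
\beta(\E\xi-1)=1,\qquad B:=\beta\,\E[\xi(\xi-1)]<\infty .
\end{equation}
When $\E\xi>1$, the first one is just a choice of units. Let $X_t$ be the point measure of the particles alive at time $t$, $N_t$ their number and $\zeta$ the extinction time. For a finite point measure $X$ we put $X(h)=\sum_{y\in X}h(y)$ and $g^X=\prod_{y\in X}g(y)$.

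Since Kesten's work \cite{K}, three cases have been studied.
\begin{enumerate}
\item If $c>2$, extinction is certain. Harris and Harris \cite{HH} found an equivalent of $\Prob_x(\zeta>t)$ and described the process conditioned to survive. Its Yaglom limit as $c\downarrow2$ is studied in \cite{Liu,BLMS}.
\item If $c=2$, extinction is certain and $\zeta$ has a stretched exponential tail \cite{K,BBS14}. Yaglom-type theorems were proved by Maillard and Schweinsberg \cite{MS}.
\item If $c<2$, the process can survive. Berestycki et al.\ obtained the survival probability as $c\uparrow2$ \cite{BBS11} and the convergence of large populations to Neveu's branching process \cite{BBS13}. The number of absorbed particles on the extinction event was studied by Corre \cite{C}.
\end{enumerate}
This article is mainly about late extinction in the third case. Set
\[
w(x)=w_c(x)=\Prob_x(\zeta=\infty),\qquad f(u)=\beta\bigl(1-u-G(1-u)\bigr).
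\]
The next result is proved in \cite{HHK} for binary branching. For general $\xi$, see \cite[Section 1]{C}.

\begin{thmh}
If $c<2$, then $w$ is the only $[0,1]$-valued solution of
\begin{equation}\label{kpp}
w''-cw'+f(w)=0,\qquad w(0)=0,\quad w(\infty)=1-q .
\end{equation}
\end{thmh}

Following \cite{SD}, we say that there is a \emph{quasi-stationary regime} if, for some $x>0$, the law of $X_t$ under $\Prob_x(\,\cdot\mid N_{t+s}=1)$ converges as $t,s\to\infty$ to the law of a finite point measure on $(0,\infty)$. Finite measures carry the weak topology. From formal computations, and from numerical work on a lattice version of the model, Derrida and Simon \cite{DS,SD} arrived at the following picture.
\begin{itemize}
\item[(P1)] There is a quasi-stationary regime for $c<2$ (in \cite{SD}, provided that the first eigenvalue of the linearised equation is isolated), and none for $c>2$.
\item[(P2)] $\Prob_x(t<\zeta<\infty)$ decays like $e^{-t/\tau}$, where $\tau\sim\frac{\pi}{2}(2-c)^{-3/2}$ as $c\uparrow2$.
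\item[(P3)] As $c\uparrow2$, the quasi-stationary population has a universal mean profile, and the logarithm of its mean size is equivalent to $\pi(2-c)^{-1/2}$.
\item[(P4)] The second moment of this size, divided by the square of its mean, appears to tend to $2$.
\end{itemize}
In \cite{SD} the whole law of the size is computed only for a different, exactly solvable model. To our knowledge, (P1)--(P4) have remained unproved. We prove them for branching Brownian motion and find the limit law and its dynamics. The lattice analogues proposed in \cite{DS} are not treated here.

Let $\langle y,z\rangle=\int_0^\infty yz\,e^{-cx}\dd x$ and let $\mathbb L^2$ be the associated Hilbert space. The operator
\[
\cL=\partial_x^2-c\,\partial_x+f'(w),
\]
with a Dirichlet condition at $0$, is self-adjoint in $\mathbb L^2$. We call $\lambda$ the bottom of the spectrum of $-\cL$.

\begin{theorem}\label{th1}
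There exists $c_1\in[0,2)$ such that there is a quasi-stationary regime if and only if $c_1<c<2$. In that case $\lambda>0$ is a simple isolated eigenvalue, with a positive eigenfunction $\phi$, and there are $\kappa,\kappa'>0$ such that for all $x>0$, as $t\to\infty$,
\begin{equation}\label{tails}
\Prob_x(t<\zeta<\infty)\sim\kappa\,\phi(x)e^{-\lambda t},\qquad \Prob_x(N_t=1)\sim\kappa'\phi(x)e^{-\lambda t}.
\end{equation}
Moreover, under $\Prob_x(\,\cdot\mid N_{t+s}=1)$, the finite-dimensional laws of $(X_{t+r})_{r\ge0}$ converge as $t,s\to\infty$ to those of a stationary process $(X^*_r)_{r\geq 0}$ which does not depend on $x$. Finally, $c_1=0$ if $\xi\equiv2$, whereas $c_1>0$ if $\xi\equiv3$.
\end{theorem}

The other results concern the limit $c\uparrow2$. Put
\[
\omega=\sqrt{1-c^2/4},\qquad L=\frac{\pi}{\omega},\qquad \ell=\frac{\arcsin\omega}{\omega}.
\]

\begin{theorem}\label{th2}
Fix $n\ge1$. For $c$ close to $2$, the spectrum of $-\cL$ begins with $n$ simple eigenvalues $\lambda=\lambda_1<\dots<\lambda_n$, and
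\begin{equation}\label{eig}
\lambda_n=\Bigl(\frac{n^2\pi^2}{(L-\ell)^2}-\frac{\pi^2}{L^2}\Bigr)\bigl(1+O(L^{-3})\bigr).
\end{equation}
In particular,
\[
\lambda=\frac{2\pi^2}{L^3}+\frac{3\pi^2}{L^4}+\frac{4\pi^2+\pi^4/3}{L^5}+O(L^{-6})\sim\frac2\pi(2-c)^{3/2}.
\]
\end{theorem}

This gives (P2), and shows that three terms of the expansion do not depend on $\xi$.

The equation $W''-2W'+f(W)=0$ has an increasing solution on $\mathbb R$ going from $0$ to $1-q$, unique up to translation \cite{KPP}. We fix the translation, and define a constant $A>0$, by
\begin{equation}\label{defA}
e^{s}W(-s)=As+o(1),\qquad s\to+\infty .
\end{equation}
The proof of Proposition \ref{wave} shows that this is possible. Let $N^*_r$ be the mass of $X^*_r$, and set
\[
\bar N=\frac{2\pi^2}{A}\,\frac{e^L}{L^3}.
\]

\begin{theorem}\label{th3}
As $c\uparrow2$, we have $\E N_0^*\sim\bar N$. The intensity of $X_0^*$ has a density $\rho$ which satisfies, uniformly in $x>0$ with $L-x\to\infty$,
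\begin{equation}\label{bulk}
\rho(x)\sim\bar N\,\frac L\pi\sin\Bigl(\frac{\pi x}{L}\Bigr)e^{-x},
\end{equation}
and, locally uniformly in $y\in\mathbb R$,
\begin{equation}\label{tip}
L^3\rho(L+y)\longrightarrow\frac{2\pi^2}{A^2}e^{-2y}\Bigl(W'(y)^2+(1-W(y))f(W(y))\Bigr).
\end{equation}
\end{theorem}

To describe the fluctuations, let $(Y_\tau)_{\tau\ge0}$ be the stationary Markov process with standard exponential marginals and transitions
\begin{equation}\label{defY}
\E\bigl[e^{-sY_\tau}\mid Y_0\bigr]=(1+s)^{\alpha-1}\exp\bigl(-Y_0((1+s)^\alpha-1)\bigr),\qquad\alpha=e^{-\tau}.
\end{equation}
It is the continuous-state branching process with mechanism $(1+s)\log(1+s)$ and immigration $\log(1+s)$. This mechanism is a shift of Neveu's, in agreement with \cite{BBS13}.

\begin{theorem}\label{th4}
As $c\uparrow2$, the finite-dimensional laws of $(N^*_{\tau/\lambda}/\bar N)_{\tau\ge0}$ converge to those of $Y$. More generally, fix $\varepsilon>0$ and $0=\tau_0<\dots<\tau_n$. Let $h_0,\dots,h_n$ be continuous functions, depending on $c$, such that $0\le h_j\le e^{-\varepsilon L}$ and $\int h_j\rho\to s_j<\infty$. Then
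\begin{equation}\label{joint}
\sum_{j=0}^nX^*_{\tau_j/\lambda}(h_j)\longrightarrow\sum_{j=0}^ns_jY_{\tau_j}\qquad\text{in law}.
\end{equation}
If $R_G>1$, we also have $\E[(N^*_0/\bar N)^k]\to k!$ for every integer $k\ge1$.
\end{theorem}

Thus, on $(0,(1-\varepsilon)L)$, the population is asymptotically the profile \eqref{bulk} multiplied by a single exponential variable. The case $k=2$ is (P4).

We work with the amplitude $K$ of the slowest mode of the nonlinear equation. This functional, its functional equation and its link with the quasi-stationary state were introduced formally in \cite[Section III.C]{SD}. Our main step is to evaluate it at the waves $w_{\tilde c}$, with $\tilde c$ slightly smaller than $c$. Infinitesimally, the equation with drift $c$ translates these waves. In a suitable norm they are close to multiples of $\phi$, so the functional equation reduces to a scalar differential equation. Theorem \ref{th2} comes from continuing the wave behind the wall up to its first critical point, a device used in \cite{C} to compute a radius of convergence. For the linear continuation this point is $-\ell$, and $w'$ is an exact ground state for a wall placed there.

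Section 2 constructs $K$, and Section 3 proves Theorem \ref{th1}. Theorems \ref{th2} and \ref{th3} are proved in Sections 4 and 5. Section 6 contains the convergence in law in Theorem \ref{th4}, and Section 7 the convergence of moments. Two estimates and two examples are deferred to the Appendix.

\section{First results on the linearised equation}

In Sections 2 and 3, constants may depend on $c$. The function $f$ is $C^2$ on $[0,1]$, with $f(0)=f(1-q)=0$ and $f'(0)=1$. On $[0,1)$, $f''$ is non-decreasing and $-B\le f''<0$. By coupling, $w$ is non-decreasing in $x$ and non-increasing in $c$. If $c<2$, then $0<w<1-q$ on $(0,\infty)$ by the Cauchy--Lipschitz theorem, and \eqref{kpp} gives
\[
w'(x)=\int_x^\infty e^{-c(y-x)}f(w(y))\dd y>0 .
\]
So $w'$ is bounded. By \eqref{kpp} and Landau's inequality $\|w'\|_\infty^2\le4\|w\|_\infty\|w''\|_\infty$, the first three derivatives of $w$ are bounded uniformly in $c$. Viewing $\cL$ as a differential expression, we have
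\begin{equation}\label{Lw}
\cL w'=0,\qquad-\cL w=f(w)-wf'(w)=\int_0^wr|f''(r)|\dd r\ge\frac{|f''(1/2)|}{8}\,w^2 .
\end{equation}

For Borel functions $v$ and $z$ with $0\le v\le1$, define
\[
S_tv(x)=1-\E_x\bigl[(1-v)^{X_t}\bigr],\qquad D^v_tz(x)=\E_x\Bigl[\sum_{y\in X_t}z(y)(1-v)^{X_t-\delta_y}\Bigr].
\]
Decomposing at the first branching time, as in \cite{McK}, shows that $u=S_tv$ and $y=D_t^vz$ are the mild solutions of
\[
\partial_tu=u''-cu'+f(u),\qquad\partial_ty=y''-cy'+f'(u)y,
\]
with Dirichlet condition and initial data $v$ and $z$. In particular $D^v_t$ is given by the Feynman--Kac formula. Since $S_tw=w$, we have $P_t:=D^w_t=e^{t\cL}$. The kernel of $P_1$ has a Gaussian bound, so that
\begin{equation}\label{point}
|P_1z(x)|\le C_x\langle z,z\rangle^{1/2}.
\end{equation}
The set $\cV=\{v:w\le v\le1\}$ is stable under $S_t$. For $v,v_1,v_2\in\cV$ and $z\ge0$, the concavity of $f$ and the comparison principle yield
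\begin{equation}\label{conc}
\begin{gathered}
S_tv_2-S_tv_1\le D_t^{v_1}(v_2-v_1),\qquad 0\le D_t^vz\le P_tz,\\
|S_tv_2-S_tv_1|\le P_t|v_2-v_1| .
\end{gathered}
\end{equation}

\begin{lemma}\label{decay}
If $c<2$, there are $C,\eta>0$ such that $P_t1\le Ce^{-\eta t}$ and, for all $v_1,v_2\in\cV$, $z\ge0$ and $t\ge0$,
\begin{equation}\label{DD}
D_t^{v_1}z\le e^{C\|v_1-v_2\|_\infty}D_t^{v_2}z .
\end{equation}
\end{lemma}

\begin{proof}
Let $\chi$ be smooth, with compact support in $[0,\infty)$, and equal to $-x^2$ near $0$. Then $\cL\chi\le-1$ near $0$, while $\cL w$ is bounded above by a negative constant away from $0$. For small $\varepsilon>0$, the function $y=w+w'+\varepsilon\chi$ therefore lies between two positive constants and satisfies $\cL y\le-\eta y$ for some $\eta>0$. This proves the first bound. By \eqref{conc}, the potentials $f'(S_tv_1)$ and $f'(S_tv_2)$ then differ by at most $Ce^{-\eta t}\|v_1-v_2\|_\infty$, and \eqref{DD} follows from the Feynman--Kac formula.
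\end{proof}

For the rest of this section, suppose that $c<2$ and that $\lambda$ is an isolated eigenvalue. It is then simple, with a positive eigenfunction $\phi$. Put $\Pi(z)=\langle z,\phi\rangle/\langle\phi,\phi\rangle$. Bounded functions belong to $\mathbb L^2$ because $c>0$. We have $\Pi(P_tz)=e^{-\lambda t}\Pi(z)$, so Lemma \ref{decay} gives $\lambda\ge\eta>0$. Let $v\in\cV$, $d_t=S_tv-w$ and $z\in\mathbb L^2$. Duhamel's formula gives
\begin{align}
0\le\Pi(v-w)-e^{\lambda T}\Pi(d_T)&\le\frac B2\int_0^Te^{\lambda t}\,\Pi(d_t^2)\dd t,\label{duh1}\\
\Pi(z)-e^{\lambda T}\Pi(D^v_Tz)&=\int_0^Te^{\lambda t}\,\Pi\bigl((f'(w)-f'(S_tv))D_t^vz\bigr)\dd t .\label{duh2}
\end{align}

\begin{lemma}\label{amp}
There exist a number $K(v)$ and a positive linear form $K'(v)[\,\cdot\,]$ such that, as $t\to\infty$,
\[
e^{\lambda t}(S_tv-w)\to K(v)\phi,\qquad e^{\lambda t}D^v_tz\to K'(v)[z]\,\phi,
\]
pointwise and in $\mathbb L^2$. They satisfy
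\begin{gather}
K(S_tv)=e^{-\lambda t}K(v),\qquad K'(S_tv)\bigl[e^{\lambda t}D^v_tz\bigr]=K'(v)[z],\label{conj}\\
K(v_2)-K(v_1)\le K'(v_1)[v_2-v_1]\le\Pi(|v_2-v_1|),\label{tang}\\
e^{-C\|v-w\|_\infty}\Pi(z)\le K'(v)[z]\le\Pi(z)\quad\text{for }z\ge0.\label{sand}
\end{gather}
\end{lemma}

\begin{proof}
We may take $z\ge0$. Both $y_t=d_t$ and $y_t=D_t^vz$ are non-negative and solve an equation $\partial_ty=\cL y-r_ty$ with $0\le r_t\le Bd_t\le Ce^{-\eta t}$. Hence, for $t\ge s$,
\[
\exp(-Ce^{-\eta s})\,P_{t-s}y_s\le y_t\le P_{t-s}y_s .
\]
By the spectral theorem and \eqref{point}, $e^{\lambda t}P_{t-s}y_s\to e^{\lambda s}\Pi(y_s)\phi$ as $t\to\infty$, in $\mathbb L^2$ and pointwise. The quantity $e^{\lambda s}\Pi(y_s)$ is non-increasing. Letting $s\to\infty$ proves the convergence. Now \eqref{conj} follows from the semigroup property, and \eqref{tang} and \eqref{sand} follow from \eqref{conc} and \eqref{DD}.
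\end{proof}

\section{Existence of the quasi-stationary regime}

Theorem \ref{th1} results from the next three propositions and from the two examples treated in Appendix \ref{examples}.

\begin{proposition}\label{thresh}
There is $c_1\in[0,2)$ such that $\lambda$ is an isolated eigenvalue if $c_1<c<2$, and is not an eigenvalue otherwise.
\end{proposition}

\begin{proof}
Conjugation by $e^{cx/2}$ turns $-\cL$ into $-\partial_x^2+c^2/4-f'(w)$ on $L^2(0,\infty)$. If $c\ge2$, the potential is constant and there is no eigenvalue. If $c<2$, this operator differs by a constant from
\[
\mathcal H_c=-\partial_x^2-U_c,\qquad U_c=f'(w_c)-f'(1-q)\ge0 .
\]
Since $U_c(\infty)=0$, the essential spectrum of $\mathcal H_c$ is $[0,\infty)$. Let $J$ be the set of $c\in(0,2)$ for which the quadratic form of $\mathcal H_c$ is negative on some compactly supported function. For $c\in J$, $\lambda$ is an isolated eigenvalue. For $c\notin J$ it is not an eigenvalue, because a ground state of $\mathcal H_c$ would be positive and concave, hence not square integrable.

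As $U_c$ increases with $c$, $c\in J$ implies $[c,2)\subset J$. When $\tilde c\uparrow c<2$, the decreasing limit of $w_{\tilde c}$ solves \eqref{kpp} and so equals $w_c$. Thus $J$ is open. Finally, $w_c\to0$ as $c\uparrow2$ by Proposition \ref{wave} below, whose proof is independent of this section. So $U_c$ tends to a positive constant and $J$ is not empty.
\end{proof}

We introduce two maps acting on pairs $(v,z)\in\cV\times\mathbb L^2$:
\[
\mathsf M_g(v,z)=\bigl(1-g(1-v),\,gz\bigr),\qquad\mathsf T_t(v,z)=\bigl(S_tv,\,e^{\lambda t}D_t^vz\bigr).
\]

\begin{proposition}\label{exist}
If $c_1<c<2$, then \eqref{tails} holds and the limit process $X^*$ exists. For $0=t_0<\dots<t_n$ and continuous $g_j:(0,\infty)\to[0,1]$,
\begin{equation}\label{gen}
\E\Bigl[\prod_{j=0}^ng_j^{X^*_{t_j}}\Bigr]=K'(v)[z],\qquad(v,z)=\mathsf R(w,\phi),
\end{equation}
where $\mathsf R=\mathsf M_{g_0}\mathsf T_{t_1-t_0}\mathsf M_{g_1}\cdots\mathsf T_{t_n-t_{n-1}}\mathsf M_{g_n}$.
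\end{proposition}

\begin{proof}
The probabilities in \eqref{tails} are $S_t1-w$ and $D_t^11$. Lemma \ref{amp} gives \eqref{tails}, with $\kappa'=K'(1)[1]>0$ and $\kappa=K(1)\ge K'(1)[1-w]>0$.

For the moment let the $g_j$ be only Borel. By the branching property,
\[
e^{\lambda(t+t_n+s)}\,\E_x\Bigl[\prod_jg_j^{X_{t+t_j}};\,N_{t+t_n+s}=1\Bigr]
\]
is the value at $x$ of the second component of $\mathsf T_t\mathsf R(u_s,z_s)$, where $(u_s,z_s)=\mathsf T_s(1,1)$. As $s\to\infty$, $u_s\to w$ uniformly and $z_s\to\kappa'\phi$ in $\mathbb L^2$.

Replacing $u_s$ by $w$ changes all the successive first components by $O(\|u_s-w\|_\infty)$. By \eqref{DD}, it multiplies the result by a factor which tends to $1$, uniformly in $t$. Replacing next $z_s$ by $\kappa'\phi$ causes an error of at most $e^{\lambda(t+t_n)}P_{t+t_n}|z_s-\kappa'\phi|(x)$. By \eqref{point}, this tends to $0$ uniformly in $t\ge1$. Lemma \ref{amp} and \eqref{tails} now show that the conditional expectation of $\prod_jg_j^{X_{t+t_j}}$ converges to the right-hand side of \eqref{gen}.

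It remains to check tightness. Take $n=0$ and $g_0=(1-1/k)\mathbf 1_{[1/k,k]}$. By \eqref{conj} and \eqref{sand}, for every $r>0$,
\[
K'(v)[z]\ge\exp(-Ce^{-\eta r})\,e^{\lambda r}\,\Pi(D^v_rz).
\]
When $k\to\infty$ we have $v\downarrow w$ and $z\uparrow\phi$, so $e^{\lambda r}D_r^vz\uparrow\phi$. As $r$ is arbitrary, $K'(v)[z]\to1$. But $g_0^X\le e^{-k}$ outside the compact set of configurations with at most $k^2$ points, all in $[1/k,k]$. This gives tightness, and hence convergence in law. The limit is stationary by construction.
\end{proof}

\begin{proposition}
If $\lambda$ is not an eigenvalue, there is no quasi-stationary regime.
\end{proposition}

\begin{proof}
Suppose that there is one, for the starting point $x$, and write $p_t(y)=\Prob_y(N_t=1)$. There is a compact interval $I\subset(0,\infty)$ which carries $X_t$ with conditional probability at least $1/2$, for all large $t$ and $s$. Hence
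\[
p_{t+s}(x)\le2D_t^{S_s1}(\mathbf 1_Ip_s)(x)\le2P_t\mathbf 1_I(x)\sup_Ip_s\le C\,P_t\mathbf 1_I(x)\,p_{s+1}(x).
\]
The last step is the parabolic Harnack inequality, applied to $p$, which solves a linear equation with bounded coefficients. As $\lambda$ is not an eigenvalue, $e^{\lambda t}P_t\mathbf 1_I\to0$ in $\mathbb L^2$, and also at $x$ by \eqref{point}. Fix a large $t$ such that $CP_t\mathbf 1_I(x)\le e^{-\lambda(t-1)-1}$. Iterating in $s$ gives
\[
\limsup_{s\to\infty}s^{-1}\log p_s(x)\le-\lambda-1/(t-1).
\]
On the other hand, $S_s1\downarrow w$ uniformly on each interval $[0,R]$, by Dini's theorem. Restricting the Feynman--Kac formula for $p_s$ to paths which stay in $(0,R)$, we get $\liminf s^{-1}\log p_s(x)\ge-\lambda^{(R)}$, where $\lambda^{(R)}$ is the first Dirichlet eigenvalue of $-\cL$ on $(0,R)$. Since $\lambda^{(R)}\downarrow\lambda$ as $R\to\infty$, this is a contradiction.
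\end{proof}

\section{Relaxation times}

From now on $c<2$ is close to $2$, and limits are taken as $c\uparrow2$. Unless we say otherwise, constants do not depend on $c$. We write
\[
\hat z(x)=e^{c(L-x)/2}z(x).
\]
The following lemma is proved in Appendix \ref{appV}.

\begin{lemma}\label{volt}
Let $0<k\le1$ and let $y''+k^2y=Uy$ on $[0,M]$, with $|U(x)|\le C_0e^{-2\gamma(M-x)}$ and $|y(M)|+|y'(M)|\le C_0$, where $\gamma>0$. Denote by $y^0$ the solution of the equation with $U=0$ which has the same Cauchy data as $y$ at $0$, so that
\begin{equation}\label{vc}
y^0(x)=y(x)-\int_0^x\frac{\sin k(x-r)}{k}\,U(r)y(r)\dd r .
\end{equation}
Then, on $[0,M]$ and with $C$ depending only on $C_0$ and $\gamma$,
\[
|y|\le C(1+M-x),\qquad|y-y^0|+|(y-y^0)'|\le Ce^{-\gamma(M-x)}.
\]
\end{lemma}

For binary branching, the asymptotics of $w$ below are essentially those of \cite{BBS11}. We need them for general $\xi$ and with an error term.

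\begin{proposition}\label{wave}
We have $w(L+\cdot)\to W$ locally in $C^2$, and $A_c:=w'(0)e^{cL/2}\to A$. There is $\gamma>0$ such that, on $[0,L]$,
\[
w(x)\le Ce^{-2\gamma(L-x)},\qquad\hat w(x)=A_c\frac{\sin\omega x}{\omega}+O(e^{-\gamma(L-x)}),
\]
and the derivative of the error term obeys the same bound.
\end{proposition}

\begin{proof}
Define $M$ by $w(M)=(1-q)/2$. If $M$ stayed bounded along a sequence, $w$ would have a non-zero bounded limit point $\tilde w\ge0$, solving the equation with $c=2$ and vanishing at $0$. The function $e^{-x}\tilde w$ would be convex, because $f(u)\le u$, and would vanish at $0$ and $\infty$. This is impossible. So $M\to\infty$, and by compactness $w(M+\cdot)$ converges locally in $C^2$ to the critical wave $W_0$ with $W_0(0)=(1-q)/2$.

The function $m=w'/w$ satisfies
\[
m''=(c-2m)m'-(f(w)/w)'>(c-2m)m' .
\]
If $m'$ were non-negative at some point, it would stay positive afterwards and $w$ would be unbounded. So $m$ decreases. Since $m(M)\to W_0'(0)/W_0(0)>0$, there is $\gamma>0$ such that $w\le e^{-2\gamma(M-x)}$ on $[0,M]$.

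The function $y=e^{c(M-x)/2}w$ solves $y''+\omega^2y=Uy$, with $U=1-f(w)/w\in[0,Bw]$. Lemma \ref{volt} applies, with $y^0=a\sin(\omega x)/\omega$ and $a=w'(0)e^{cM/2}$. The pair $(y^0(M),(y^0)'(M))$ is bounded, and each of its limit points $(b_0,-a_0)$ satisfies
\[
e^sW_0(-s)=a_0s+b_0+O(e^{-\gamma s}),\qquad s\ge0 .
\]
Thus the limit point is unique. Moreover $a_0>0$, since $s\mapsto e^sW_0(-s)$ is positive, convex and tends to $0$ at $-\infty$. Hence \eqref{defA} holds with $W=W_0(\cdot+b_0/a_0)$ and $A=a_0e^{b_0/a_0}$.

We have shown that $a\cos(\omega M)\to-a_0$ and $a\sin(\omega M)/\omega\to b_0$. So $a\to a_0$ and $M=jL-b_0/a_0+o(1)$ for some odd $j\geq 1$. If $j\ge3$, then $y(3L/2)\le-a/\omega+C<0$, which is absurd. Therefore $j=1$, which proves the two limits. The estimates follow by applying Lemma \ref{volt} to $\hat w$ on $[0,L]$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th2}]
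Put $V=1-f'(w)$, so that $0\le V\le Bw$. The equation $-\cL z=(k^2-\omega^2)z$ is equivalent to
\begin{equation}\label{schr}
\psi''+k^2\psi=V\psi,\qquad\psi=\hat z .
\end{equation}
By Proposition \ref{wave}, there is $\nu\in(0,1/2]$ such that $V\ge2\nu^2$ on $[L,\infty)$. For $0<k\le\nu$, let $\psi_k$ be the solution of \eqref{schr} which is square integrable at infinity and satisfies $\psi_k(L)=w'(L)$. Note that $w'(L)\to W'(0)>0$, and that $\psi_\omega=\widehat{w'}$ by \eqref{Lw}. Comparison with constant potentials gives
\begin{equation}\label{right}
0<\psi_k(x)\le Ce^{-\nu(x-L)}\quad(x\ge L),\qquad|\psi_k'(L)|\le C .
\end{equation}
In particular, Lemma \ref{volt} applies to $\psi_k$ on $[0,L]$.

Let $j,k\in(0,\nu]$, $\Delta=|k^2-j^2|$ and $y=\psi_k-\psi_j$. Then $y(L)=0$, and integrating the derivative of the Wronskian gives $w'(L)|y'(L)|=\Delta\int_L^\infty\psi_j\psi_k\le C\Delta$. Since $y''+j^2y=Vy-(k^2-j^2)\psi_k$, variation of constants from $L$ yields
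\[
|y(x)|\le C\Delta(1+L-x)^3+(L-x)\int_x^LV|y| .
\]
Dividing by $(1+L-x)^3$ and using Gronwall's lemma, we obtain
\begin{equation}\label{lip}
|\psi_k-\psi_j|\le C\Delta(1+L-x)^3\quad\text{on }[0,L].
\end{equation}
The derivatives of $\sin(kr)/k$ and $\cos(kr)$ with respect to $k^2$ are bounded by $r^3$ and $r^2$. So \eqref{vc}, \eqref{lip} and the exponential bound on $V$ show that $(\psi_k^0(L),(\psi_k^0)'(L))$ is a $C$-Lipschitz function of $k^2$.

This pair is known at $k=\omega$. Indeed $w''(0)=cw'(0)$, so $\psi_\omega(0)=A_c$ and $\psi_\omega'(0)=cA_c/2$. As $\sin\omega\ell=\omega$ and $\cos\omega\ell=c/2$,
\[
\psi^0_\omega(x)=A_c\frac{\sin\omega(x+\ell)}{\omega},\qquad\bigl(\psi_\omega^0(L),(\psi_\omega^0)'(L)\bigr)=(-A_c,-cA_c/2).
\]
After decreasing $\nu$, we may therefore assume that $(\psi_k^0)'(L)\le-A/2$ for all $k\le\nu$. We can then write
\[
\psi_k^0(x)=\alpha_k\frac{\sin k(L-\ell_k-x)}{k},\qquad\ell_k=\frac1k\arctan\frac{k\,\psi^0_k(L)}{(\psi_k^0)'(L)},
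\]
where $\alpha_k>0$ and $\ell_k$ are $C$-Lipschitz functions of $k^2$, with $\alpha_\omega=A_c$ and $\ell_\omega=\ell$.

The spectrum of $-\partial_x^2+V$ below $2\nu^2$ consists of simple positive eigenvalues. For $k\le\nu$, $k^2$ is one of them if and only if $\psi_k^0(0)=0$, that is, $k(L-\ell_k)\in\pi\mathbb Z$. For large $L$, the function $k\mapsto k(L-\ell_k)$ increases continuously from $0$. Hence $\lambda_n=k_n^2-\omega^2$, where $k_n(L-\ell_{k_n})=n\pi$. Since $\ell_{k_n}=\ell+O(|\lambda_n|)$,
\[
\lambda_n=\frac{n^2\pi^2}{(L-\ell)^2}-\frac{\pi^2}{L^2}+O(|\lambda_n|L^{-3}).
\]
This is \eqref{eig}. The expansion of $\lambda$ follows from $\ell=1+\pi^2/(6L^2)+O(L^{-4})$.
\end{proof}

We now normalise $\phi$ by $\hat\phi=\psi_{k_1}$. Observe that $\Pi(z)=\int\hat z\hat\phi\big/\int\hat\phi^2$. We shall use the norm
\[
\|z\|=\Pi(|z|).
\]

\begin{corollary}\label{est}
The following estimates hold.
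\begin{enumerate}
\item[(i)] Each of $\hat w$, $\widehat{w'}$ and $\hat\phi$ equals $A_c\sin(\omega x)/\omega+O(1)$ on $[0,L]$, and is $O(e^{-\nu(x-L)})$ on $[L,\infty)$. Moreover $\phi(L+\cdot)\to W'$ locally uniformly.
\item[(ii)] $\hat w\sim\hat\phi\sim A\sin(\omega x)/\omega$ uniformly in $x>0$ with $L-x\to\infty$. On $[0,L]$, both $\hat w$ and $\hat\phi$ lie between two positive constant multiples of $\min(x,1+L-x)$. On $[0,\infty)$ we have $\phi\le Cw$.
\item[(iii)] $\int\hat\phi^2\sim\int\hat w^2\sim A^2L^3/(2\pi^2)$, $\ \|w-\phi\|\to0$ and $\Pi(w^2)\le CL^{-3}$.
\end{enumerate}
\end{corollary}

\begin{proof}
The first part of (i) follows from Proposition \ref{wave}, \eqref{right} and \eqref{lip}, since $k_1^2-\omega^2=\lambda=O(L^{-3})$. The second part follows from continuous dependence in \eqref{schr} on $k$ and on the Cauchy data at $L$.

We have $\psi^0_{k_1}=\alpha_{k_1}\sin(k_1x)/k_1$, with $\alpha_{k_1}\to A$ and $\pi/k_1=L+O(1)$. The errors in Lemma \ref{volt} vanish at $0$, so they are $O(\min(1,x)e^{-\gamma(L-x)})$. This gives the equivalents in (ii), and the two-sided bounds on $[0,L-R]$ for a large fixed $R$. On $[L-R,L+R]$ we use the convergence of $w$ and $\phi$ to the positive functions $W$ and $W'$. Take $R$ so large that $f'(W(R))<0$. On $[L+R,\infty)$ we then have $V-k_1^2=c^2/4-f'(w)-\lambda\ge c^2/4$, so that $\phi\le\phi(L+R)\le Cw$ there.

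Finally, (iii) follows by integration, the integral $\int w\hat w\hat\phi$ being bounded.
\end{proof}

\section{Mean profile}

We use the symmetric operator $\cG=\int_0^\infty P_t\dd t$, which preserves bounded functions by Lemma \ref{decay}.

\begin{lemma}\label{dens}
The intensity of $X_0^*$ has density
\[
\rho=\frac{e^{-cx}}{\langle\phi,\phi\rangle}\Bigl(\phi^2+(1-w)\,\cG\bigl(|f''(w)|\phi^2\bigr)\Bigr).
\]
\end{lemma}

\begin{proof}
Fix $c$ and a continuous $h$ with values in $[0,1]$. Apply \eqref{gen} with $n=0$ and $g_0=1-\varepsilon h$, so that $v=w+\varepsilon h(1-w)$ and $z=(1-\varepsilon h)\phi$. By \eqref{duh2},
\[
\frac{1-\E\bigl[(1-\varepsilon h)^{X^*_0}\bigr]}{\varepsilon}=\Pi(h\phi)+\int_0^\infty\Pi\Bigl(\frac{f'(w)-f'(S_tv)}{\varepsilon}\,e^{\lambda t}D_t^vz\Bigr)\dd t .
\]
By \eqref{conc} and \eqref{DD}, as $\varepsilon\downarrow0$ we have $(S_tv-w)/\varepsilon\to P_t(h(1-w))$ and $e^{\lambda t}D^v_tz\to\phi$. The argument of $\Pi$ in the integral is at most $B\phi\,P_t1$. Monotone convergence on the left and dominated convergence on the right give
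\[
\E X^*_0(h)=\Pi(h\phi)+\Pi\bigl(|f''(w)|\,\phi\,\cG(h(1-w))\bigr).
\]
The symmetry of $\cG$ concludes the proof.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th3}]
Let $z$ be bounded and continuous, and let $Z$ be a bounded solution of $\cL Z=-z$ with $Z(0)=0$; one such solution is $\cG z$. Then $Z'$ is bounded and $\bigl(e^{-cx}(Z'w'-Zw'')\bigr)'=-e^{-cx}zw'$. So $Z$ is unique, and
\begin{equation}\label{green}
\cG z(x)=w'(x)\int_0^x\frac{e^{cy}}{w'(y)^2}\int_y^\infty z(r)w'(r)e^{-cr}\dd r\dd y .
\end{equation}
Equation \eqref{kpp} gives $\cL f(w)=f''(w)w'^2$. We thus have the exact identity
\[
\cG\bigl(|f''(w)|w'^2\bigr)=f(w).
\]
For $z=|f''(w)|\phi^2$ and for $z=|f''(w)|w'^2$, the inner integral in \eqref{green} equals $e^{-cL}$ times, respectively,
\[
\int_y^\infty|f''(w)|\,w'\,\hat\phi^2\qquad\text{and}\qquad\int_y^\infty|f''(w)|\,w'\,\widehat{w'}{}^2 .
\]
Fix $R>0$. The second integral is bounded below by a positive constant for $y\le L+R$. Both integrands decay exponentially with the distance to $L$, uniformly in $c$, and they have the same limit after a shift by $L$. So the difference of the two integrals tends to $0$, uniformly in $y$. It follows that $\cG(|f''(w)|\phi^2)\sim f(w)$ uniformly on $(0,L+R]$. By Lemma \ref{dens} and Corollary \ref{est}(iii), on this interval
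\[
\rho\sim\frac{2\pi^2}{A^2L^3}\,e^{c(L-x)}\bigl(\phi^2+(1-w)f(w)\bigr).
\]
This implies \eqref{tip}. When $L-x\to\infty$, the last bracket is equivalent to $w$, and \eqref{bulk} follows from Corollary \ref{est}(ii) and $(2-c)L\to0$.

Finally, $w=\cG(-\cL w)\ge\cG(w^2)/C$ by \eqref{Lw}. Since $\phi\le Cw$, we get for all $x>0$
\begin{equation}\label{rhob}
\rho(x)\le CL^{-3}e^{c(L-x)/2}\hat w(x)\le C\bar Nxe^{-x/2}.
\end{equation}
By dominated convergence, $\E N^*_0/\bar N\to\int_0^\infty xe^{-x}\dd x=1$.
\end{proof}

\section{Law of the population size}

We first compute $K$ near the half-line $\{w+s\phi:s\ge0\}$.

\begin{proposition}\label{key}
Let $s\ge0$, and let $v=v_c\in\cV$ satisfy $\|v-w-s\phi\|\to0$. Then
\[
K(v)\to\log(1+s),\qquad K'(v)[\phi]\to\frac1{1+s}.
\]
\end{proposition}

\begin{proof}
Put $v^s=\min(w+s\phi,1)$. We have $0\le w+s\phi-v^s\le(w+s\phi)^2$, so $\|v^s-w-s\phi\|\to0$ by Corollary \ref{est}. By \eqref{tang}, the functions $s\mapsto K(v^s)$ are $1$-Lipschitz, and they vanish at $0$. It is enough to argue along a sequence $c\uparrow2$ for which they converge to some function $F$. For any family $v$ as in the statement, \eqref{tang} shows that $K(v)\to F(s)$. With $v_1=v$ and $v_2=v^r$, it also shows that each limit point $p\in[0,1]$ of $K'(v)[\phi]$ satisfies
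\begin{equation}\label{super}
F(r)\le F(s)+p\,(r-s)\qquad\text{for all }r\ge0 .
\end{equation}
It therefore suffices to prove that $F(s)=\log(1+s)$ for all $s$.

Fix $s>0$ at which $F$ is differentiable, and put $b=\log(1+s)$. Let $\tilde c<c$ be the drift whose length parameter is $L-b$, and take $v=w_{\tilde c}\in\cV$. Since $c=2\sqrt{1-\pi^2/L^2}$, Theorem \ref{th2} gives
\begin{equation}\label{cc}
c-\tilde c\sim2\pi^2b/L^3\sim b\lambda .
\end{equation}
The ratio $e^{c(L-x)/2}/e^{\tilde c(L-b-x)/2}$ tends to $e^b=1+s$ uniformly on $[0,L]$, and is bounded on $[L,\infty)$. We apply Corollary \ref{est}(i) at $c$ and at $\tilde c$. It shows that $\hat v$ and $\widehat{v'}$ both equal $(1+s)\hat\phi+o(L)$ on $[0,L]$, and are $O(e^{-\nu(x-L)})$ beyond. Hence
\begin{equation}\label{vv}
\|v-w-s\phi\|\to0,\qquad\|v'-(1+s)\phi\|\to0 .
\end{equation}

We claim that, for each $c$,
\begin{equation}\label{exact}
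\lambda K(v)=(c-\tilde c)\,K'(v)[v'] .
\end{equation}
Indeed $v''-cv'+f(v)=-(c-\tilde c)v'$. So $y_t=v-S_tv$ solves a linear equation with bounded potential, zero initial and boundary data, and source $(c-\tilde c)v'$. Consequently $0\le y_t\le Ct$ for $t\le1$, and $y_t/t\to(c-\tilde c)v'$ pointwise as $t\downarrow0$. By \eqref{conj}, \eqref{tang} and \eqref{DD},
\[
K'(v)[y_t]\le(1-e^{-\lambda t})K(v)\le K'(S_tv)[y_t]\le e^{C_ct}K'(v)[y_t],
\]
where $C_c$ may depend on $c$. Dividing by $t$ and letting $t\downarrow0$ proves \eqref{exact}.

By \eqref{super} and \eqref{vv}, $K'(v)[v']\to(1+s)F'(s)$. With \eqref{cc}, the identity \eqref{exact} becomes in the limit
\[
F(s)=(1+s)\log(1+s)\,F'(s).
\]
This holds for almost every $s$, and $F$ is Lipschitz. So $F$ is a constant multiple of $\log(1+s)$. To find the constant, note that $S_tv^s-w\le se^{-\lambda t}\phi$ by \eqref{conc}. Then \eqref{duh1} and Corollary \ref{est} give
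\[
0\le\Pi(v^s-w)-K(v^s)\le\frac{Bs^2}{2\lambda}\Pi(\phi^2)\le Cs^2 .
\]
Thus $F(s)=s+O(s^2)$, and the constant is $1$.
\end{proof}

The test functions of Theorem \ref{th4} are not close to multiples of $\phi$, but they become so after a time much shorter than $1/\lambda$. Let us call a family $h=h_c$ \emph{small} if $\Pi(h)=O(1)$ and $0\le h\le e^{-\varepsilon L}$ for some fixed $\varepsilon>0$. Constants may now depend on the family. The next lemma is proved in Appendix \ref{appS}.

\begin{lemma}\label{smooth}
If $h$ is small, then $P_th\le Cw+L^{-3}$ for all $t\ge0$, and $P_th\le Cw$ for all $t\ge L^2$.
\end{lemma}

We call a family of pairs $(v,z)$ \emph{admissible} if $v\in\cV$, $v\le Cw+h$ for some small $h$, and $0\le z\le Cw$. We say that it has \emph{limit} $(s,\sigma)$ if $\Pi(v-w)\to s$ and $\Pi(z)\to\sigma$.

\begin{proposition}\label{adm}
If $(v,z)$ is admissible with limit $(s,\sigma)$, then $K(v)\to\log(1+s)$ and $K'(v)[z]\to\sigma/(1+s)$.
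\end{proposition}

\begin{proof}
Let $T=L^{5/2}$, so that $\lambda T\to0$, and let $d_t=S_tv-w$. Since $P_tw\le w$, \eqref{conc} and Lemma \ref{smooth} give $d_t\le Cw+L^{-3}$ and $D_t^vz\le Cw$. Hence
\[
\Pi(d_t^2)+\Pi(d_tD_t^vz)\le C\,\Pi(w^2)+CL^{-3}\,\Pi(w+d_t)\le CL^{-3}.
\]
The functions $P_T(v-w)-d_T$ and $P_Tz-D^v_Tz$ are non-negative. By \eqref{duh1} and \eqref{duh2}, their norms are therefore $O(TL^{-3})$, which tends to $0$.

Let $y$ be either $v-w$ or $z$. Then $0\le P_{L^2}y\le Cw$. The Cauchy--Schwarz inequality, the spectral theorem and Corollary \ref{est}(iii) give
\[
\|P_Ty-e^{-\lambda T}\Pi(y)\phi\|\le Ce^{-\lambda_2(T-L^2)}\Bigl(\frac{\langle w,w\rangle}{\langle\phi,\phi\rangle}\Bigr)^{1/2}\longrightarrow0,
\]
because $\lambda_2\sim3\pi^2/L^2$. We conclude that $\|S_Tv-w-s\phi\|\to0$ and $\|e^{\lambda T}D^v_Tz-\sigma\phi\|\to0$. The result follows from Proposition \ref{key} and \eqref{conj}.
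\end{proof}

\begin{proof}[Proof of the convergence in law in Theorem \ref{th4}]
We may assume $\varepsilon<1$. We first check that $\Pi(h_j)\to s_j$. We have $\Pi(h_j)=\int h_j\rho_0$, with $\rho_0=e^{-cx}\phi/\langle\phi,\phi\rangle$. Let $x_0=(1-\varepsilon/2)L$. By \eqref{bulk} and Corollary \ref{est}, $\rho_0\sim\rho$ uniformly on $(0,x_0]$. On $[x_0,\infty)$ we have $\hat h_j\le1$, so \eqref{rhob} gives
\[
\int_{x_0}^\infty h_j(\rho+\rho_0)\le CL^{-3}\int\hat w\le C/L .
\]
Thus $\Pi(h_j)\to s_j$, and $h_j$ is small.

Let $(v,z)$ be admissible with limit $(s,\sigma)$, and put $g_j=e^{-h_j}$. Since
\[
0\le h_j-(1-v)(1-g_j)\le e^{-\varepsilon L}(h_j+v),
\]
the pair $\mathsf M_{g_j}(v,z)$ is admissible with limit $(s+s_j,\sigma)$.

For $\tau>0$, the pair $\mathsf T_{\tau/\lambda}(v,z)$ is admissible by Lemma \ref{smooth}. Suppose that it has limit $(s',\sigma')$ along a subsequence. Proposition \ref{adm} and \eqref{conj} give
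\[
\log(1+s')=\alpha\log(1+s),\qquad\frac{\sigma'}{1+s'}=\frac{\sigma}{1+s},\qquad\alpha=e^{-\tau}.
\]
So this pair has limit $\bigl((1+s)^\alpha-1,\ \sigma(1+s)^{\alpha-1}\bigr)$.

Identify $(s,\sigma)$ with the function $y\mapsto\sigma e^{-sy}$. The pair $(w,\phi)$ corresponds to the constant $1$. In the limit, $\mathsf M_{g_j}$ is multiplication by $e^{-s_jy}$, $\mathsf T_{\tau/\lambda}$ is the transition operator \eqref{defY}, and $(v,z)\mapsto K'(v)[z]$ is integration against $e^{-y}\dd y$. Formula \eqref{gen} therefore gives
\[
\E\exp\Bigl(-\sum_jX^*_{\tau_j/\lambda}(h_j)\Bigr)\longrightarrow\E\exp\Bigl(-\sum_js_jY_{\tau_j}\Bigr).
\]
The $h_j$ may be multiplied by arbitrary positive constants, so \eqref{joint} follows. The statement about $N^*$ is the case $h_j=s_j/\bar N$, by Theorem \ref{th3}.
\end{proof}

\section{Case where $R_G>1$}

The convergence of moments in Theorem \ref{th4} follows from the convergence in law and the next bound.

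\begin{proposition}
If $R_G>1$, there is $\varepsilon>0$ such that $\E\bigl[(1+\varepsilon/\bar N)^{N_0^*}\bigr]$ stays bounded as $c\uparrow2$.
\end{proposition}

\begin{proof}
Put $Q=1-w$. Choose $\delta>0$ with $1+\delta<R_G$, and let $B_1=\beta G''(1+\delta)/2$. Suppose that, on some time interval starting at $0$,
\begin{equation}\label{ss}
0\le d_t\le\delta,\qquad(\partial_t-\cL)d_t\ge B_1d_t^2 .
\end{equation}
Then $y_t=Q+d_t$ satisfies $\partial_ty\ge y''-cy'+\beta(G(y)-y)$ and $y_t(0)\ge1$. So $(y_{t-r}^{X_r})_{r\le t}$ is a non-negative local supermartingale, and
\begin{equation}\label{sm}
\E_x\bigl[(Q+d_0)^{X_t}\bigr]\le Q(x)+d_t(x).
\end{equation}
We apply this twice.

The constant $h=1/\bar N$ is small, by the previous section. For $t\le L^2$, take $d_t=\varepsilon e^{t/L^2}(P_th+w)$. By \eqref{Lw} and Lemma \ref{smooth},
\[
(\partial_t-\cL)d_t\ge L^{-2}d_t+\varepsilon w^2/C,\qquad d_t^2\le C\varepsilon\bigl(\varepsilon w^2+L^{-3}d_t\bigr).
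\]
So \eqref{ss} holds for small $\varepsilon$. Moreover $d_{L^2}\le C_1\varepsilon w$.

By Corollary \ref{est}(ii), there is $C_2$ such that $2w\le C_2\phi$ on $[0,L]$. Put
\[
\chi_t=e^{-2\lambda t}w+C_2(e^{-\lambda t}-e^{-2\lambda t})\phi .
\]
Then $\chi_0=w$, $0\le\chi_t\le Ce^{-\lambda t}w$, and
\[
(\partial_t-\cL)\chi_t=e^{-2\lambda t}\bigl(-\cL w-2\lambda w+C_2\lambda\phi\bigr)\ge e^{-2\lambda t}w^2/C .
\]
On $[L,\infty)$ we have used that $w$ is bounded below and that $\lambda\to0$. Hence $C_1\varepsilon\chi_t$ satisfies \eqref{ss} for all $t\ge0$, if $\varepsilon$ is small. By \eqref{sm} and the branching property, for $t\ge L^2$,
\begin{equation}\label{expb}
\E_x\bigl[(Q+\varepsilon h+\varepsilon w)^{X_t}\bigr]\le Q(x)+C\varepsilon e^{-\lambda t}w(x).
\end{equation}

Let $\Phi_t=e^{\lambda t}\sum_{y\in X_t}\phi(y)Q^{X_t-\delta_y}$, which has mean $\phi(x)$. Expanding the product and using $\phi\le Cw$, we get
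\[
(Q+\varepsilon h+\varepsilon w)^{X_t}-Q^{X_t}\ge\frac{\varepsilon}{C}\,e^{-\lambda t}(1+\varepsilon h)^{N_t-1}\Phi_t .
\]
Take $x=L$, and recall that $\E_x[Q^{X_t}]=Q(x)$. By \eqref{expb}, the mean of $(1+\varepsilon h)^{N_t}$ under the probability $(\Phi_t/\phi(L))\cdot\Prob_L$ is at most $C$. Under this probability, $N_t$ converges in law to $N_0^*$ as $t\to\infty$, by Lemma \ref{amp} and \eqref{gen} with $n=0$ and constant $g_0$. Fatou's lemma finishes the proof.
\end{proof}

\appendix
\section{Appendix}

\subsection{Proof of Lemma \ref{volt}}\label{appV}

Variation of constants from $M$ gives
\[
|y(x)|\le C_0(1+M-x)+(M-x)\int_x^M|Uy| .
\]
So $\bar y=|y|/(1+M-x)$ satisfies $\bar y(x)\le C_0+\int_x^M(1+M-r)|U(r)|\bar y(r)\dd r$, and $\bar y\le C$ by Gronwall's lemma. By \eqref{vc}, $y-y^0$ and its derivative are then bounded by
\[
C\int_0^x(1+M-r)^2e^{-2\gamma(M-r)}\dd r\le Ce^{-\gamma(M-x)} .
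\]
This proves the lemma.\qed

\subsection{Proof of Lemma \ref{smooth}}\label{appS}

We may assume $\varepsilon<1$. Let $x_0=(1-\varepsilon/2)L$ and $x_1=(1-\varepsilon/4)L$. By Corollary \ref{est}, $\hat w$ and $\hat\phi$ are at least $x/C$ on $[0,x_1]$. Since $\Pi(h)=O(1)$, it follows that $\int_0^{x_0}y\hat h(y)\dd y\le CL^3$. For $y\ge x_0$ we have $\hat h(y)\le1\le y$.

Let $H_t$ be the Dirichlet heat kernel of $\partial_x^2$ on $(0,\infty)$. It satisfies
\[
H_t(x,y)\le xy\,t^{-3/2}e^{-(x-y)^2/4t},\qquad\int_0^\infty H_t(x,y)\,y\dd y=x .
\]
As $V\ge0$, we have $\widehat{P_th}\le e^{\omega^2t}H_t\hat h$. Thus, for $t\le L^2$,
\begin{equation}\label{heat}
\widehat{P_th}(x)\le Cx\Bigl(1+L^3t^{-3/2}e^{-(x-x_0)_+^2/4t}\Bigr).
\end{equation}
The bracket is bounded when $t=L^2$, and also when $x=x_1$. Hence $P_{L^2}h\le Cw$ on $[0,x_1]$, and $P_th(x_1)\le Cw(x_1)$ for all $t\le L^2$.

On $[x_1,\infty)$ we have $h\le e^{-\varepsilon L}\le w(x_1)\le w$. Since $\cL w\le0$, the maximum principle gives $P_th\le Cw$ on $[x_1,\infty)$ for $t\le L^2$. In particular $P_{L^2}h\le Cw$ everywhere. This bound persists at later times because $P_tw\le w$.

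There remains the region $x\le x_1$, $t\le L^2$. If $t\le1$, then $P_th\le e^{1-\varepsilon L}$. If $t\ge1$, then \eqref{heat} gives $P_th\le CL^4e^{-c\varepsilon L/8}$. Both bounds are smaller than $L^{-3}$ for large $L$.\qed

\subsection{Binary and ternary branching}\label{examples}

We keep the notation of Proposition \ref{thresh}; here $q=0$. As $c\downarrow0$, $w_c$ increases to a solution $w_0$ of \eqref{kpp} with $c=0$, which is determined by conservation of energy. The potentials $U_c$ decrease to the corresponding potential $U_0$.

Suppose that $\xi\equiv2$. Then $1-w_0=\frac32\cosh^{-2}z$ and $U_0=3\cosh^{-2}z$, where $z=x/2+z_1$ and $\tanh z_1=1/\sqrt3$. The function $\psi=5\tanh^3z-3\tanh z$ solves $\psi''+U_0\psi=0$. Since $1/3<3/5$, it has a zero $x_2>0$, with $\psi'(x_2)>0$. Assume that $\mathcal H_0\ge0$. The solution $\chi$ with $\chi(0)=0$ and $\chi'(0)=1$ is then positive and concave. The constant Wronskian $\chi'\psi-\chi\psi'$ tends to $2\chi'(\infty)\ge0$ at infinity, but it is negative at $x_2$. This contradiction shows that $\mathcal H_0$ has negative spectrum. So does $\mathcal H_c\le\mathcal H_0$ for every $c\in(0,2)$, and $c_1=0$.

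Suppose that $\xi\equiv3$. Then $1-w_0=\sqrt2/\cosh z$ and $U_0=3\cosh^{-2}z$, where now $z=x/\sqrt2+z_1$ and $e^{z_1}=1+\sqrt2$. Thus
\[
\int_0^\infty xU_0(x)\dd x=6\log(4-2\sqrt2)=0.950\ldots<1 .
\]
For $c\le1$ we have $U_c\le U_1$, and $U_1$ decays exponentially because $(1,0)$ is a saddle point for \eqref{kpp}. By dominated convergence, $\int xU_c<1$ for small $c$. Since $\psi(x)^2\le x\int\psi'^2$ whenever $\psi(0)=0$, this implies $\mathcal H_c\ge0$ (Bargmann's criterion). Hence $c_1>0$.\qed

\begin{thebibliography}{99}
\bibitem{BBS11} J. Berestycki, N. Berestycki and J. Schweinsberg. Survival of near-critical branching Brownian motion. \emph{J. Stat. Phys.} 143 (2011), 833--854.
\bibitem{BBS13} J. Berestycki, N. Berestycki and J. Schweinsberg. The genealogy of branching Brownian motion with absorption. \emph{Ann. Probab.} 41 (2013), 527--618.
\bibitem{BBS14} J. Berestycki, N. Berestycki and J. Schweinsberg. Critical branching Brownian motion with absorption: survival probability. \emph{Probab. Theory Related Fields} 160 (2014), 489--520.
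\bibitem{BLMS} J. Berestycki, J. Liu, B. Mallein and J. Schweinsberg. The Yaglom limit for branching Brownian motion with absorption and slightly subcritical drift. arXiv:2409.08789.
\bibitem{C} P.-A. Corre. Number of particles absorbed in a BBM on the extinction event. arXiv:1611.01833.
\bibitem{DS} B. Derrida and D. Simon. The survival probability of a branching random walk in presence of an absorbing wall. \emph{Europhys. Lett.} 78 (2007), 60006.
\bibitem{HH} J. W. Harris and S. C. Harris. Survival probabilities for branching Brownian motion with absorption. \emph{Electron. Commun. Probab.} 12 (2007), 81--92.
\bibitem{HHK} J. W. Harris, S. C. Harris and A. E. Kyprianou. Further probabilistic analysis of the Fisher--Kolmogorov--Petrovskii--Piscounov equation: one sided travelling-waves. \emph{Ann. Inst. H. Poincar\'e Probab. Statist.} 42 (2006), 125--145.
\bibitem{K} H. Kesten. Branching Brownian motion with absorption. \emph{Stochastic Process. Appl.} 7 (1978), 9--47.
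\bibitem{KPP} A. Kolmogorov, I. Petrovsky and N. Piscounov. \'Etude de l'\'equation de la diffusion avec croissance de la quantit\'e de mati\`ere et son application \`a un probl\`eme biologique. \emph{Bull. Univ. \'Etat Moscou A} 1 (1937), 1--25.
\bibitem{Liu} J. Liu. A Yaglom type asymptotic result for subcritical branching Brownian motion with absorption. arXiv:2004.02084.
\bibitem{MS} P. Maillard and J. Schweinsberg. Yaglom-type limit theorems for branching Brownian motion with absorption. arXiv:2010.16133.
\bibitem{McK} H. P. McKean. Application of Brownian motion to the equation of Kolmogorov--Petrovskii--Piskunov. \emph{Comm. Pure Appl. Math.} 28 (1975), 323--331.
\bibitem{SD} D. Simon and B. Derrida. Quasi-stationary regime of a branching random walk in presence of an absorbing wall. \emph{J. Stat. Phys.} 131 (2008), 203--233.
\end{thebibliography}
\end{document}
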